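\documentclass[11pt,a4paper]{article}
\usepackage[margin=23mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
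\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\newcommand{\lau}[1]{(\kern-.2em( #1 )\kern-.2em)}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Point defects on a real curve\\
\large -- The analytic Langlands correspondence for the compact form --}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantum Hitchin system of a real curve of arbitrary genus $g\geq2$, with the compact real form of $G$ along every oval. As in the description of Hitchin's system by $3$d mixed BF theory, we realise the Hamiltonians as point defects on an unreduced space of bundles. When the defects lie on the real locus, their sum is an elliptic operator on a compact manifold. For every simple $G$ this shows that the symmetric Beilinson--Drinfeld operators are essentially self-adjoint and that the joint spectrum is discrete. For $G=SL_2$ we determine the spectrum completely. It is simple, and it consists of exactly those real opers whose monodromy extends over the handlebody bounded by the curve. The eigenfunctions are labelled by multicurves on the quotient surface and they diagonalise the Hecke operators. This establishes the analytic Langlands correspondence for the compact form of $SL_2$ in every genus $g\geq2$.
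\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and summary of main results}

Hitchin's integrable system \cite{H} was quantised by Beilinson and Drinfeld \cite{BD}. They obtained a commutative algebra $\A$ of differential operators on half-forms over the moduli stack $\Bun_G(C)$, whose characters are the opers on the curve $C$ for the Langlands dual Lie algebra. Their construction is algebraic, and it does not say which characters are eigenvalues on a Hilbert space.

\medskip

This question is the subject of the \emph{analytic Langlands correspondence}, proposed by Teschner \cite{Te} and by Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}. It predicts that $\A$ and the Hecke operators have a discrete joint spectrum on square-integrable half-densities, and that this spectrum is the set of opers satisfying a topological reality condition. The version over $\RR$, in which $C$ is a real curve and each oval carries a real form of $G$, was formulated by Gaiotto and Witten \cite{GW} and in \cite{EFK4}. Much has been proved in genus $0$ with marked points. See \cite{EFK1,EFK3} for $PGL_2$, and \cite{MTV,Ry} for the Gaudin model, which is the genus $0$ case of the compact form. To our knowledge, the spectrum has not been determined for any non-abelian group in genus $g\geq2$. Two obstacles are that the space of bundles is usually not compact and that $\A$ usually contains no elliptic operator.

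\medskip

The purpose of this paper is to solve the problem for the compact real form of $SL_2$, and its analytic half for the compact form of any simple group. Our starting point is an idea from the variational formulation of Hitchin's system by Caudrelier, Harland, Singh and Vicedo \cite{CHSV}, which builds on \cite{VW}. In that work the Hamiltonians are not expanded in a basis of differentials. Each is the value of an invariant polynomial of the Higgs field $L$ at a point of $C$, a so-called \emph{type B defect}, and is lifted to an unreduced space of bundles whose symmetry is gauged afterwards. The flow of a defect is generated by a Lax partner with one simple pole, which determines the velocity of the transition functions.

We use the freedom to choose the points. If $x$ lies on an oval carrying the compact form, then $\langle L(x),L(x)\rangle$ is a \emph{definite} quadratic form in $L(x)$. A Higgs field cannot vanish at too many points, so a sum of sufficiently many such defects is elliptic. Moreover, there is a gauge with constant transition functions in which the unreduced space is compact and the Lax partner is an explicit series. This makes it possible to follow the spectrum as the curve varies.

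\bigskip

We now state the results. Let $C$ be a compact Riemann surface of genus $g\geq2$ with an antiholomorphic involution $\tau$ which has fixed points. The quotient $\Sigma=C/\tau$ is a surface with boundary, possibly non-orientable, and $\Gamma=\pi_1(\Sigma)$ is free of rank $g$. We have $C=\Omega/\Gamma$, where $\Gamma\subset PGL_2(\RR)$ is a Schottky group with domain of discontinuity $\Omega\subset\PP^1$. Let $K\subset G$ be the compact form. The stack of real bundles which reduce to $K$ along the ovals is $\M/K$, where $\M=\Hom(\Gamma,K)\cong K^g$. The Hilbert space of half-densities is therefore $\mathcal H=L^2(\M)^K$.

\begin{theoremA}
Let $G$ be simple and simply connected. Then $\mathcal H$ has an orthonormal basis of real-analytic joint eigenfunctions of $\A$. The opers which occur form a closed discrete set and have finite multiplicity. Every symmetric element of $\A$ is essentially self-adjoint on $C^\infty(\M)^K$.
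\end{theoremA}

For $G=SL_2$, an oper is an operator $\partial_z^2-T(z)$, where $T\,dz^2$ is a $\Gamma$-invariant holomorphic quadratic differential on $\Omega$.

\begin{definition}\label{def:hb}
An oper is a \emph{real handlebody oper} if $T(\bar z)=\overline{T(z)}$ and the ratio $\phi$ of two independent solutions is single-valued on $\Omega$. We normalise $\phi$ so that $\phi(\bar z)=\overline{\phi(z)}$.
\end{definition}

The condition on $\phi$ says that the projective monodromy factors through $\Gamma$, which is the fundamental group of the handlebody $(C\times[-1,1])/\ZZ_2$. A \emph{multicurve} on $\Sigma$ is an isotopy class of finite, possibly empty, unions of disjoint non-contractible simple closed curves. Parallel and boundary-parallel components are allowed.

\begin{theoremB}
Let $G=SL_2$.
\begin{itemize}
\item[$(i)$] An oper occurs in the spectrum of $\A$ on $\mathcal H$ if and only if it is a real handlebody oper. It then has multiplicity one.
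\item[$(ii)$] Taking the image of $\phi^{-1}(\RR\PP^1)$ in the interior of $\Sigma$ gives a bijection from the spectrum to the set of multicurves on $\Sigma$.
\item[$(iii)$] Each joint eigenfunction is an eigenfunction of the Hecke operator $\mathsf H_x$ at the pair of points $x,\bar x$. The eigenvalue is $c\,\im\big(y_1(x)\overline{y_2(x)}\big)$, where $y_1,y_2$ are real solutions of the oper with unit Wronskian and $c\neq0$ is a constant.
\end{itemize}
\end{theoremB}

In higher rank we prove only Theorem A and do not identify which opers occur. We do not treat the other real forms or the correspondence over $\CC$.

\medskip

In \S\ref{sec:bundles} we describe the real bundles and the flow of a defect. In \S\ref{sec:quantum} we write the quantised defects as sums of squares and prove Theorem A. The explicit formula is a half-form version of Bernard's Ward identities \cite{Ber}. Sums of quadratic point evaluations also arise as inverse metrics of integrable $\sigma$-models \cite{CY,De}, and \cite{BLPT} relates Laplace-type operators of such models to quantum Hitchin Hamiltonians.

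In \S\ref{sec:hecke} we show that every eigenvalue is a real handlebody oper. The Hecke operators and their differential equation are due to \cite{EFK2,EFK4}, following \cite{BD}, and we derive the form that we need. In \S\ref{sec:spectrum} we prove the converse and the multiplicity statement by deforming $\Sigma$ to a trivalent graph, where the eigenfunctions become spin networks. The link between real monodromy and multicurves goes back to Faltings \cite{Fa} and Goldman \cite{Go}. Following a real level set through a deformation is the method of Eremenko and Gabrielov \cite{EG} in genus $0$. Examples are given in \S\ref{sec:examples}, and Appendix \ref{app} contains the estimates on Poincar\'e series.

\section{Real bundles and point defects}\label{sec:bundles}

\subsection{The Schottky gauge}

The interior of $\Sigma$ carries a complete conformal hyperbolic metric with funnel ends. It is thus the quotient of the upper half-plane $\HH$ by a convex cocompact group $\Gamma\subset\mathrm{Isom}(\HH)=PGL_2(\RR)$. Letting $\Gamma$ act on $\PP^1$ by M\"obius transformations gives $C=\Omega/\Gamma$, with $\tau$ induced by $z\mapsto\bar z$. We call the components of $\Omega\cap\RR\PP^1$ \emph{real intervals}. They cover the ovals of $C$. We fix a real point $o\in\Omega$, and use the same symbol for a point of $\Omega$ and its image in $C$.

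Let $G$ be a simple complex group and $\sigma$ its conjugation with respect to $K$. The invariant form $\langle\,,\rangle$ on $\g$ is normalised so that long roots have square length $2$. By a \emph{real bundle} we mean a holomorphic $G$-bundle $P$ with a $\sigma$-equivariant antiholomorphic involution which lifts $\tau$ and has fixed points over every oval. The fixed points form a $K$-bundle over the ovals, and a \emph{real framing} is a fixed point over $o$.

A homomorphism $\rho:\Gamma\to G$ defines the bundle $P_\rho=(\Omega\times G)/\Gamma$. It has a flat frame over $\Omega$, and hence a framing at $o$. It is real if $\rho\in\M$. Let $\Bun_G(C,o)$ be the moduli stack of framed bundles.

\begin{proposition}\label{prop:moduli}
The map $\rho\mapsto P_\rho$ is a bijection from $\M$ to the isomorphism classes of real bundles with a real framing. The map $\Hom(\Gamma,G)\to\Bun_G(C,o)$ is a local isomorphism at every point of $\M$.
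\end{proposition}

\begin{proof}
Cut $C$ along the ovals. By Donaldson's solution of the Dirichlet problem \cite{Do}, a holomorphic bundle on the resulting bordered surface has a unique reduction to $K$ with flat Chern connection and prescribed boundary values. (The result is stated there for vector bundles. It passes to $G$ through a faithful representation, because the heat flow preserves the totally geodesic subspace $G/K$.) Take as boundary values the $K$-bundle of fixed points. By uniqueness the solution is invariant under the involution, so it descends to a flat $K$-bundle on $\Sigma$, with holonomy $\rho\in\M$. A parallel frame over $\HH$ is holomorphic and is real along the real intervals. It extends to $\Omega$ by reflection and identifies the bundle with $P_\rho$. Uniqueness also shows that $\rho$ depends only on the framed isomorphism class.

For $\rho\in\M$, holomorphic automorphisms of $P_\rho$ and holomorphic sections of $\ad P_\rho$ are parallel. Hence $\Bun_G(C,o)$ is a manifold near $P_\rho$, with tangent space $H^1(C,\ad P_\rho(-o))$ of dimension $g\dim G$. It remains to show that the differential is injective. A cocycle $c$ lies in its kernel if there is a holomorphic $f:\Omega\to\g$ with $f(o)=0$ and $f(\gamma z)=\Ad_{\rho(\gamma)}f(z)+c_\gamma$. The kernel is stable under conjugation, so we may assume that $c$ takes values in $\kk$ and that $\sigma f(\bar z)=f(z)$. Then $f-\sigma f$ is a harmonic section of a flat unitary bundle on $C$ which vanishes on the ovals, so it is zero. Thus $f$ is holomorphic and $\kk$-valued, whence $f=0$ and $c=0$.
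\end{proof}

Changing the real framing conjugates $\rho$, so $\M$ is an unreduced configuration space with residual gauge group $K$. Let $\K=\det R\Gamma(C,\ad P(-o))$ be the canonical bundle of $\Bun_G(C,o)$. We trivialise $\K^{1/2}$ near $\M$ by a square root $\nu$ of the holomorphic Haar form on $G^g$. Half-densities on $\M/K$ then become $K$-invariant functions on $\M$, and their norm becomes the $L^2$ norm for Haar measure.

\subsection{The flow of a defect}

For $u\in\g$ and a finite point $x\in\Omega\setminus\Gamma o$, set
\begin{equation}\label{eq:m}
m_u(z)=\sum_{\gamma\in\Gamma}\Big(\frac1{\gamma^{-1}z-x}-\frac1{\gamma^{-1}o-x}\Big)\Ad_{\rho(\gamma)}u\,.
\end{equation}
The series converges for $\rho$ in a complex neighbourhood of $\M$, locally uniformly in $z$, $x$ and the group $\Gamma$; see \S\ref{app:conv}. Relabelling the sum gives
\begin{equation}\label{eq:auto}
m_u(\gamma z)=\Ad_{\rho(\gamma)}m_u(z)+m_u(\gamma o)\,,\qquad m_u(o)=0\,.
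\end{equation}
The poles of $m_u$ lie on $\Gamma x$. With $t=z-x$ we write
\begin{equation}\label{eq:laurent}
m_u=t^{-1}u+r_0u+t\,r_1u+\dots\,,\qquad r_0,r_1\in\mathrm{End}\,\g\,.
\end{equation}
Reglue $P_\rho$ at $x$ by $1+\epsilon m_u$. Multiplication by $1-\epsilon m_u$ turns sections of the new bundle into holomorphic functions on $\Omega$. By \eqref{eq:auto}, their multipliers are obtained by moving $\rho$ along the vector field $E_u(x)$ given by
\begin{equation}\label{eq:E}
E_u(x)\,\rho(\gamma)=-m_u(\gamma o)\,\rho(\gamma)\,.
\end{equation}
So $E_u(x)$ represents the class of $t^{-1}u$ in $H^1(C,\ad P_\rho(-o))$. For $u=L(x)$, the function $m_u$ is, up to sign, the Lax partner of the defect $\frac12\langle L(x),L(x)\rangle$ in \cite{CHSV}, and \eqref{eq:E} is the equation of motion of the transition functions.

\begin{proposition}\label{prop:span}
If $x$ is real and $u\in\kk$, then $E_u(x)$ is tangent to $\M$. If $x_1,\dots,x_n$ are real points, distinct in $C\setminus\{o\}$, and $n\geq2g$, then these fields at the $x_i$ span $T_\rho\M$ for every $\rho\in\M$.
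\end{proposition}

\begin{proof}
The coefficients in \eqref{eq:m} are real when $z=\gamma o$ and $x$ is real, which gives the first claim. By Serre duality, a covector annihilating all the $E_u(x_i)$ is a section of $\ad P_\rho\otimes\omega_C(o-\sum_ix_i)$. The line bundle here has degree $2g-1-n<0$ and $\ad P_\rho$ is flat unitary, so the section vanishes.
\end{proof}

\section{The quantum Hamiltonians}\label{sec:quantum}

\subsection{The Beilinson--Drinfeld operators}\label{sec:BD}

We recall what we need from \cite{BD}; see also \cite{EFK1}. Let $\B_x$ be the space of framed bundles with a trivialisation on the formal disc at $x$. The group $G\lau t$ acts on it from the right by regluing. Put $\Lambda=\g[[t]]$ and $\Lambda_b=\Ad_b\Lambda$ for $b\in G\lau t$. Then
\begin{equation}\label{eq:tate}
\K_{Pb}=\K_P\otimes\det\big(\Lambda_b/\Lambda\cap\Lambda_b\big)\otimes\det\big(\Lambda/\Lambda\cap\Lambda_b\big)^{-1}.
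\end{equation}
A lift of $b$ to $\K$ is a choice of non-zero vector in the product of the last two lines, and these lifts form Tate's central extension. Its Lie algebra acts on local sections of $\K^{1/2}$ at the critical level. Writing $u_n$ for the operator given by the standard lift of $t^nu$, we have
\begin{equation}\label{eq:KM}
[u_m,u'_n]=[u,u']_{m+n}-m\,h^\vee\langle u,u'\rangle\,\delta_{m+n,0}\,.
\end{equation}
The sections pulled back from $\Bun_G(C,o)$ are those killed by all $u_n$ with $n\geq0$. They are preserved by
\begin{equation}\label{eq:S}
S(x)=\tfrac12\sum_a(u_a)_{-1}(u_a)_{-1}\,,
\end{equation}
where $\{u_a\}$ is an orthonormal basis, which we take in $i\kk$. This operator is the quantised defect at $x$.

Let $G$ be simply connected. By \cite{BD}, the algebra $\A$ of all global differential operators on half-forms over $\Bun_G(C)$ is commutative, and is the algebra of functions on the space of opers. On $G$-invariant sections, $S(x)$ acts as an element of $\A$ which does not depend on $o$. This element is holomorphic in $x\in C$ and transforms as a quadratic differential under M\"obius changes of coordinate. For $G=SL_2$ the $S(x)$ generate $\A$, and the oper $\partial_z^2-T$ is the character $S(x)\mapsto T(x)$.

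\subsection{Defects as sums of squares}

Put $E_a=E_{u_a}(x)$, $v=\sum_a[r_0u_a,u_a]$ and $v_a=\langle v,u_a\rangle$. Divergences are taken with respect to the Haar form.

\begin{proposition}\label{prop:formula}
In the trivialisation $\nu$ we have
\begin{equation}\label{eq:formula}
2S(x)=\sum_a\big(E_a+\tfrac12\dv E_a\big)^2+\tfrac12\sum_aE_a(v_a)-\tfrac14\langle v,v\rangle+h^\vee\tr r_1\,.
\end{equation}
In particular, for real $x$ the operator $S(x)$ on $\M$ is symmetric, has real coefficients and has non-negative principal symbol.
\end{proposition}

\begin{proof}
Near $\M$ the space $\B_x$ is the product of $G^g$ with $G[[t]]$, the second factor comparing the formal trivialisation with the flat frame. We work on the slice where this factor is $1$. By the derivation of \eqref{eq:E}, the Laurent series of $m_u$ acts there as the vector field $E_u$, which is tangent to the slice. Hence on the slice
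\begin{equation}\label{eq:slice}
u_{-1}=D_u-(r_0u)_0-(r_1u)_1-\dots\,,\qquad D_u=E_u+\tfrac12d_u\,,
\end{equation}
for a function $d_u(\rho)$ which is linear in $u$. Let $F$ be a pulled-back section and put $D_a=D_{u_a}$. Apply \eqref{eq:slice} to the left factor in \eqref{eq:S}, and commute the non-negative modes to the right using \eqref{eq:KM}. This gives
\begin{equation}\label{eq:ward}
2S(x)F=\Big(\sum_aD_a^2-\sum_av_aD_a+h^\vee\tr r_1\Big)F\,.
\end{equation}

To find $d_u$ we may take $u$ to be a root vector. Then $t^{-1}u$ lies in a parahoric subalgebra, so it normalises a pro-unipotent open subgroup $U\subset G[[t]]$. It therefore defines a vector field on the finite-dimensional manifold $\B_x/U$, whose canonical bundle is $\K$ tensored with the invariant volume form of $G[[t]]/U$. The operator $u_{-1}$ is the Lie derivative on half-forms along this field. Indeed, both are lifts of $t^{-1}u$ to Tate's extension, and they cannot differ by a scalar because $u$ has non-zero weight.

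Thus $d_u$ is a divergence. We compute it as the trace of $\xi\mapsto[\xi,t^{-1}u]$, in a frame consisting of invariant fields on $G^g$ and of the fields $t^nu_b$ with $n\geq0$. The first set contributes $\dv E_u$. For $n\geq1$ the bracket is $t^{n-1}[u_b,u]$, which has no diagonal entry. For $n=0$, equation \eqref{eq:slice} gives the contribution
\[
-\sum_b\big\langle u_b,r_0[u_b,u]\big\rangle=\langle v,u\rangle\,.
\]
So $d_u=\dv E_u+\langle v,u\rangle$, and substituting in \eqref{eq:ward} gives \eqref{eq:formula}.

For real $x$ and $\rho\in\M$, the maps $r_0,r_1$ preserve $\kk$. Each $E_a$ is $i$ times a real vector field and each $v_a$ is imaginary. The last claim follows.
\end{proof}

\subsection{Discreteness of the spectrum}

Choose $4g$ real points $x_i$ which are distinct in $C\setminus\{o\}$, and set
\begin{equation}\label{eq:Delta}
\Delta=\sum_{i=1}^{4g}S(x_i)\,.
\end{equation}

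\begin{proof}[Proof of Theorem A]
By Propositions \ref{prop:span} and \ref{prop:formula}, $\Delta$ is a symmetric, $K$-invariant, elliptic operator with analytic coefficients on the compact manifold $\M$. Hence $\mathcal H$ is the orthogonal sum of its eigenspaces. These are finite-dimensional and consist of real-analytic functions, and their eigenvalues tend to $+\infty$. On invariants $\Delta$ acts as an element of the commutative algebra $\A$, so $\A$ preserves each eigenspace.

Transposition of operators on half-forms and the real structure of $\Bun_G(C)$ both preserve $\A$, since $\A$ consists of all global operators (see \cite{EFK1} for transposition). Their composite $D\mapsto D^\dagger$ is the formal adjoint on $C^\infty(\M)^K$. This is clear over the dense open set where $\M/K$ is a manifold. It then holds everywhere by continuity, after lifting $D$ and $D^\dagger$ to $K$-invariant operators on $\M$.

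So $\A$ acts on each eigenspace of $\Delta$ by commuting normal matrices, which can be diagonalised simultaneously. Since $\Delta$ is a continuous function on the space of opers, every compact set of opers contains finitely many eigenvalues, counted with multiplicity. Finally, a symmetric operator with an orthonormal basis of eigenvectors in its domain is essentially self-adjoint.
\end{proof}

\begin{remark}
Our domain is the space of smooth half-densities on the whole real stack, including the reducible bundles. We do not discuss self-adjoint extensions from smaller domains.
\end{remark}

\section{Hecke operators and monodromy}\label{sec:hecke}

From now on $G=SL_2$, with standard basis $\se,\sh,\sff$ and $h^\vee=2$. Let $\psi$ be a joint eigenfunction, so that $S(x)\psi=T(x)\psi$. Since $S(x)$ is symmetric for real $x$, we have $T(\bar x)=\overline{T(x)}$. The function $\psi$ extends holomorphically to a neighbourhood of $\M$. The map $SL_2^g\to PGL_2^g$ is a local isomorphism, so we may regard $F=\psi\nu$ locally as a section of $\K^{1/2}$ over the moduli of framed $PGL_2$-bundles.

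\subsection{Modifications at a pair of conjugate points}

Let $s_x=t^{\sh/2}\in PGL_2\lau t$. The line in \eqref{eq:tate} is spanned by $(t^{-1}\sff)\otimes\se^{-1}$, and we let $\tilde s_x$ be the corresponding lift. It acts on local sections of $\K^{1/2}$, up to sign. Scalars have weight zero, so they do not appear in the first two of the following relations, and the third then follows from \eqref{eq:KM}:
\begin{equation}\label{eq:flow}
\tilde s_x^{-1}\se_0\tilde s_x=\se_{-1}\,,\qquad
\tilde s_x^{-1}\sff_0\tilde s_x=\sff_1\,,\qquad
\tilde s_x^{-1}\sh_0\tilde s_x=[\se_{-1},\sff_1]=\sh_0+2\,.
\end{equation}
For $k\in G$, the modified bundle $P_\rho ks_x$ depends only on the point $y=kB$ of $G/B=\PP^1$, where $B$ has Lie algebra $\CC\sh+\CC\sff$. By \eqref{eq:flow}, $\tilde s_xF$ is killed by $\sff_0$ and has weight $2$. Hence $k\mapsto(k\tilde s_xF)(P_\rho)$ is a $1$-form in $y$, with values in $\K^{1/2}_{P_\rho}$. Likewise $\tilde s_x\sff_{-1}F$ is killed by $\sff_0$ and has weight $0$, so that $k\mapsto(k\tilde s_x\sff_{-1}F)(P_\rho)$ is a function of $y$.

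Now modify $P_\rho$ at two points, with data $(x,y)$ and $(x',y')$. The two loop groups act in a commuting way. Suppose that $x\in\HH$ and $x'=\bar x$, and that $(y,y')$ lies on the sphere $\mathbb S\subset\PP^1\times\PP^1$ of pairs of orthogonal lines. Then the modified bundle is real. By Proposition \ref{prop:moduli} for $PGL_2$, it is $P_{\rho'}$ for a unique $\rho'\in SO(3)^g$, which depends analytically on the data. Since $\M\times\HH\times\mathbb S$ is simply connected, we can choose continuously a lift of $\rho'$ to $\M$ and a sign for the action on $\K^{1/2}$.

Applying both modifications to $F$ and dividing by $\nu(\rho)$ gives a $2$-form $\Psi$. It is holomorphic near $\mathbb S$, and holomorphic in $(x,x')$ near the locus $x'=\bar x$. We set
\begin{equation}\label{eq:hecke}
\beta(x,x')=\int_{\mathbb S}\Psi\,,\qquad(\mathsf H_x\psi)(\rho)=\beta(x,\bar x)\,.
\end{equation}
Thus $\mathsf H_x$ integrates $\psi(\rho')$ over $\mathbb S$ against the half-density factor supplied by \eqref{eq:tate}. Up to a constant, it is the Hecke operator of \cite{EFK2,EFK4} at the pair $x,\bar x$, written in the coordinate $z$.

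\begin{proposition}\label{prop:ode}
We have $\partial_x^2\beta=T(x)\beta$ and $\partial_{x'}^2\beta=T(x')\beta$.
\end{proposition}

\begin{proof}
We have $s_{x+\epsilon}=s_x(1-\epsilon/t)^{\sh/2}$. Hence, modulo $\epsilon^3$,
\[
\tilde s_x^{-1}\tilde s_{x+\epsilon}=(1+c_1\epsilon+c_2\epsilon^2)\exp\big(-\tfrac\epsilon2\sh_{-1}-\tfrac{\epsilon^2}4\sh_{-2}\big)\,,
\]
where $c_1,c_2$ are constants depending only on the loop group. Rescaling $t$ and $\epsilon$ by a common factor multiplies both lifts on the left by the same element, and leaves the exponential unchanged. So $c_1=c_2=0$, and
\[
\partial_x^2\tilde s_x=\tilde s_x\big(\tfrac14\sh_{-1}^2-\tfrac12\sh_{-2}\big)\,.
\]
On the other hand, \eqref{eq:S} reads $S(x)=\frac14\sh_{-1}^2-\frac12\sh_{-2}+\se_{-1}\sff_{-1}$. Using \eqref{eq:flow} we obtain
\[
T(x)\,\tilde s_xF=\partial_x^2\tilde s_xF+\se_0\,\tilde s_x\sff_{-1}F\,.
\]
Apply $k=\exp(y\se)$ and the modification at $x'$. The last term becomes the $y$-derivative of an expression which is a function of $y$ and a $1$-form in $y'$. Therefore $(\partial_x^2-T(x))\Psi$ is the exterior derivative of a holomorphic $1$-form defined near the whole of $\mathbb S$, and its integral vanishes. The argument for $x'$ is the same.
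\end{proof}

\subsection{Collision on the real locus}

The group $\Hom(\Gamma,\pm1)$ acts on $\M$ by multiplication.

\begin{proposition}\label{prop:collision}
Let $I$ be a real interval and let $x_0\in I\setminus\Gamma o$ be a finite point. Then $\beta$ extends holomorphically to a neighbourhood of $(x_0,x_0)$, and
\begin{equation}\label{eq:collision}
\beta(x,x')=c_I\,(x-x')\big(\psi(\chi_I\rho)+O(x-x')\big)\,,
\end{equation}
with $c_I\neq0$ and $\chi_I\in\Hom(\Gamma,\pm1)$ independent of $\psi$ and $\rho$.
\end{proposition}

\begin{proof}
Fix a point of $\mathbb S$, and conjugate the basis $\se,\sh,\sff$ by an element of $K$ so that this point is the pair of eigenlines of $\sh$. The doubly modified bundle $P'$ is obtained by regluing along a fixed circle around $x_0$ with
\[
\Big(\frac{z-x}{z-x'}\Big)^{\sh/2}.
\]
This loop is holomorphic in $(x,x')$ and is the identity when $x=x'$. So $\rho'$ extends holomorphically to the diagonal, where it agrees with $\rho$ in $SO(3)^g$. Its lift there is $\chi_I\rho$, and $\chi_I$ is constant by connectedness.

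Inside the circle, $\ad P'=\se\,\OO(x'-x)\oplus\sh\,\OO\oplus\sff\,\OO(x-x')$. The first summand contributes to $\K_{P'}\otimes\K_{P_\rho}^{-1}$ the line
\[
\det\big(\OO(x')/\OO\big)\otimes\det\big(\OO(x')/\OO(x'-x)\big)^{-1}.
\]
Taking the class of $(z-x')^{-1}$ in both quotients gives a generator which is regular across the diagonal and restricts there to the canonical trivialisation. The generator used to define $\tilde s_x\tilde s_{x'}$ has instead the class of $1$ in the second quotient. In that quotient $(z-x')^{-1}=(x-x')^{-1}\cdot1$, so the regular generator is $x-x'$ times the one used before. The third summand gives a second such factor, up to sign.

Passing to $\K^{1/2}$, we find that $\Psi|_{\mathbb S}$ equals $(x-x')\big(\psi(\chi_I\rho)+O(x-x')\big)$ times a non-zero constant multiple of the invariant area form. Integration gives \eqref{eq:collision}.
\end{proof}

We fix a real interval $I_0$ and choose the lift of $\rho'$ so that $\chi_{I_0}=1$.

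\begin{theorem}\label{thm:monodromy}
The eigenvalue $\partial_z^2-T$ is a real handlebody oper. If $y_1,y_2$ are solutions on $\HH$ which are real on $I_0$ and have unit Wronskian, then
\[
\mathsf H_x\psi=c\,\im\big(y_1(x)\overline{y_2(x)}\big)\,\psi\,,
\]
where $c\neq0$ is independent of $\psi$.
\end{theorem}

\begin{proof}
For each real interval $I$, let $y_1^I,y_2^I$ be solutions with unit Wronskian which are real on $I$, continued to the two half-planes through $I$. By Proposition \ref{prop:ode}, $\beta$ solves the oper equation in $x$. Its Cauchy data at $x=x'$ are given by \eqref{eq:collision}. Therefore
\[
\beta(x,x')=\pm c_I\,\psi(\chi_I\rho)\big(y_1^I(x)y_2^I(x')-y_2^I(x)y_1^I(x')\big)
\]
near the diagonal, with a sign fixed by the convention for the Wronskian. By analyticity, for all $x\in\HH$,
\begin{equation}\label{eq:eigen}
(\mathsf H_x\psi)(\rho)=\pm2ic_I\,\psi(\chi_I\rho)\,\im\big(y_1^I(x)\overline{y_2^I(x)}\big)\,.
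\end{equation}
The case $I=I_0$ is the stated eigenvalue equation.

Choose $\rho$ with $\psi(\rho)\neq0$, and compare \eqref{eq:eigen} for $I_0$ and for any other $I$. We see that $\im(y_1\overline{y_2})$ vanishes on every real interval. So $\phi=y_1/y_2$, defined on $\HH$, maps every real interval into $\RR\PP^1$. By Schwarz reflection it extends to a single-valued meromorphic function on $\Omega$.
\end{proof}

\section{The spectrum for $SL_2$}\label{sec:spectrum}

\subsection{Real handlebody opers and multicurves}

We use two theorems on projective structures. Let $\mathcal T$, $\mathcal P$ and $\mathcal{ML}$ be the spaces of marked complex structures, marked projective structures and measured laminations on the closed surface underlying $C$. Thurston's theorem \cite{KT} states that grafting is a homeomorphism $\mathrm{Gr}:\mathcal{ML}\times\mathcal T\to\mathcal P$. The theorem of Scannell and Wolf \cite{SW} states that, for each $\lambda\in\mathcal{ML}$, the map sending $Y$ to the complex structure of $\mathrm{Gr}_\lambda Y$ is a homeomorphism of $\mathcal T$. Hence each marked curve carries exactly one projective structure with grafting lamination $\lambda$, and this structure depends continuously on the curve.

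For a multicurve $\mu$ on $\Sigma$, let $N_\mu\subset C$ be the union of the ovals and the preimage of $\mu$. Let $T_\mu$ be the oper on $C$ whose grafting lamination is $N_\mu$, with weight $\pi$ on each component. Distinct multicurves give distinct laminations, and hence distinct opers. The following is the classical description of real monodromy \cite{Fa,Go}, in the form that we need.

\begin{proposition}\label{prop:graft}
For a real handlebody oper $T$, the image $\mu$ of $\phi^{-1}(\RR\PP^1)$ in the interior of $\Sigma$ is a multicurve, and $T=T_\mu$.
\end{proposition}

\begin{proof}
The function $\phi$ is locally injective, and $\phi\circ\gamma$ is a real M\"obius transform of $\phi$ for each $\gamma\in\Gamma$. So $N=\phi^{-1}(\RR\PP^1)/\Gamma$ is a compact $\tau$-invariant $1$-manifold in $C$ containing the ovals. The Poincar\'e metric of $\PP^1\setminus\RR\PP^1$ pulls back to a complete hyperbolic metric on $C\setminus N$. Thus $\phi$ identifies the universal cover of each component with a half-plane, and the holonomy of each component is faithful.

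Suppose that one component is a disc. Its boundary has trivial holonomy, so the adjacent component is also a disc and $C$ is a sphere. This is impossible, so no component of $N$ is contractible and $\mu$ is a multicurve.

Each component of $C\setminus N$ is now the union of its convex core, which may be a single geodesic, and of funnels. A funnel develops onto a sector of angle $\pi/2$, bounded by the axis of its holonomy and by a real interval joining the fixed points. The two funnels meeting along a component of $N$ thus form a grafting annulus of angle $\pi$. Removing these annuli and regluing the cores gives a hyperbolic surface $Y$, and the projective structure is $\mathrm{Gr}_{\pi N}Y$.
\end{proof}

Let $\mathrm{mult}(\mu,C)$ be the dimension, possibly zero, of the joint eigenspace with eigenvalue $T_\mu$. By Theorem \ref{thm:monodromy} and Proposition \ref{prop:graft}, every eigenvalue is some $T_\mu$. It remains to show that $\mathrm{mult}(\mu,C)=1$ for all $\mu$ and $C$.

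\subsection{Deforming the curve}

The marked real curves with quotient $\Sigma$ are parametrised by the Teichm\"uller space of $\Sigma$, which is connected. The manifold $\M$ and the Hilbert space $\mathcal H$ do not depend on the point of this space.

\begin{proposition}\label{prop:constant}
The number $\mathrm{mult}(\mu,C)$ does not depend on $C$.
\end{proposition}

\begin{proof}
We show that it is constant near any given $C_0$. Represent the nearby curves by a continuous family of groups $\Gamma$, keeping $o$ and the points $x_i$ of \eqref{eq:Delta} fixed. By \eqref{eq:formula} and \S\ref{app:conv}, the coefficients of the $S(x_i)$ vary continuously in $C^\infty(\M)$.

Choose $R$ outside the spectrum of $\Delta$ at $C_0$, and larger than the value of $\Delta$ on the oper $T_\mu$ for all curves near $C_0$. This is possible because $T_\mu$ is continuous in $C$. By ellipticity, the spectral projector of $\Delta$ below $R$ has constant finite rank near $C_0$ and is continuous as a map from $L^2$ to the Sobolev space $H^2$. On its range the $S(x_i)$ are commuting Hermitian matrices which depend continuously on $C$. Their joint eigenvalues, with multiplicity, therefore vary continuously. A quadratic differential is determined by its values at $4g$ points, so the corresponding opers vary continuously in $\mathcal P$.

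By Thurston's theorem their grafting laminations vary continuously as well. These laminations lie in the discrete set of multicurves with weights in $\pi\ZZ$, so they are constant. Hence the number of eigenvalues below $R$ with lamination $\pi N_\mu$ is constant near $C_0$. By the choice of $R$, this number is $\mathrm{mult}(\mu,C)$.
\end{proof}

\subsection{Degeneration to a trivalent graph}\label{sec:degen}

Choose $3g-3$ disjoint arcs which cut $\Sigma$ into hexagons, and consider the dual trivalent graph, whose edges $e$ correspond to the arcs. A \emph{colouring} assigns $j_e\in\frac12\ZZ_{\geq0}$ to each edge so that, at every vertex, the three labels satisfy the triangle inequalities and have integer sum. Colourings parametrise two sets.
\begin{itemize}
\item[$(a)$] By the theory of normal curves, multicurves correspond bijectively to colourings, with $2j_e$ the minimal number of intersections with the arc $e$.
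\item[$(b)$] The space $\mathcal H$ is the space of $L^2$ functions of the edge holonomies which are invariant under gauge transformations at the vertices. By the Peter--Weyl theorem it has an orthonormal basis of spin networks $\psi_j$, one for each colouring \cite{Ba}. The Casimir operator $C_e$ of the edge $e$ acts on $\psi_j$ by $j_e(j_e+1)$.
\end{itemize}

For each vertex take a copy of $\PP^1$ with three real marked points, and a real M\"obius coordinate vanishing at each of them. Along each edge glue the two coordinates by $tt'=\pm q$, where $q>0$ is small and the signs are chosen so that the upper half-planes assemble into $\Sigma$. This defines a marked real curve $C_q$. All gluing maps are M\"obius, so $\zeta_e=t/\sqrt q$ is a real M\"obius coordinate for its Schottky uniformisation. The arc $e$ is the upper half of the circle $|\zeta_e|=1$. Let $S_q^e(x)$ be the defect at the point $\zeta_e=x$, written in the coordinate $\zeta_e$.

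\begin{proposition}\label{prop:limit}
For $K$-invariant $\psi$, uniformly in $\frac12\leq|x|\leq2$,
\[
\big\|\big(S_q^e(x)-x^{-2}C_e\big)\psi\big\|_{L^2}=O(\sqrt q)\,\|\psi\|_{H^2}\,.
\]
\end{proposition}

The proof is in \S\ref{app:degen}. We can now conclude.

\begin{proof}[Proof of Theorem B]
The operator $\Delta_0=\sum_eC_e$ is the Laplacian in the edge holonomies. It is self-adjoint on the invariant part of $H^2$ and has compact resolvent. By Proposition \ref{prop:limit}, $\Delta_q=\sum_eS_q^e(1)$ converges to $\Delta_0$ in the norm-resolvent sense. Its spectral projector below any $R$ outside the spectrum of $\Delta_0$ converges as a map $L^2\to H^2$. The range of this projector is spanned by joint eigenfunctions of $\A$, because $\Delta_q\in\A$.

The joint spectrum of the $C_e$ is simple. Hence, for each colouring $j$ and all small $q$, there is a joint eigenfunction $\psi_{j,q}$ converging to $\psi_j$ in $H^2$, whose joint eigenspace is one-dimensional. Its eigenvalue satisfies
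\begin{equation}\label{eq:Tlimit}
T_{j,q}(\zeta_e)\longrightarrow\frac{j_e(j_e+1)}{\zeta_e^2}\qquad\text{uniformly on }\tfrac12\leq|\zeta_e|\leq2\,.
\end{equation}
By Theorem \ref{thm:monodromy} and Proposition \ref{prop:graft}, $T_{j,q}=T_\mu$ for some multicurve $\mu$. Let $n(j)$ be the colouring of this multicurve, for the given $q$.

The limiting equation in \eqref{eq:Tlimit} has the solutions $\zeta_e^{j_e+1}$ and $\zeta_e^{-j_e}$. So on the arc $\zeta_e=e^{i\theta}$, $0\leq\theta\leq\pi$, the function $\im(y_1\overline{y_2})$ converges in $C^1$ to a non-zero multiple of $\sin(2j_e+1)\theta$. It vanishes at both endpoints for every $q$, since these are real points. For small $q$ it therefore has exactly $2j_e$ interior zeros. These are the points where the arc meets $\phi^{-1}(\RR\PP^1)$, so
\begin{equation}\label{eq:ineq}
n(j)_e\leq j_e\qquad\text{for all }e\,.
\end{equation}

Fix a colouring $j^0$ and let $J$ be the finite set of colourings with $j_e\leq j^0_e$ for all $e$. Take $q$ so small that the above holds for all $j\in J$ and that, by \eqref{eq:Tlimit}, the opers $T_{j,q}$ are distinct. Distinct opers have distinct multicurves, by Proposition \ref{prop:graft}. So $n$ is an injective map $J\to J$, hence a permutation, and \eqref{eq:ineq} forces it to be the identity.

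Thus the multicurve $\mu$ with colouring $j^0$ has $\mathrm{mult}(\mu,C_q)=1$. By Proposition \ref{prop:constant}, $\mathrm{mult}(\mu,C)=1$ for every $C$ and every $\mu$. The spectrum is therefore simple and equals $\{T_\mu\}$. Every eigenvalue is a real handlebody oper by Theorem \ref{thm:monodromy}, and every real handlebody oper is some $T_\mu$ by Proposition \ref{prop:graft}. This proves $(i)$ and $(ii)$, and $(iii)$ is contained in Theorem \ref{thm:monodromy}.
\end{proof}

\section{Examples}\label{sec:examples}

We write $\psi_\mu$ for the eigenfunction with eigenvalue $T_\mu$.

\subsection{The ground state}

The oper $T=0$ has $\phi(z)=z$, so it corresponds to the empty multicurve. We claim that $\psi_\emptyset$ can be taken positive. The lowest eigenfunction $\psi_+$ of $\Delta$ on $\M$ is simple and positive. It is therefore $K$-invariant and a joint eigenfunction of $\A$, with some eigenvalue $T_+$. For real $x$, conjugating \eqref{eq:formula} by $\psi_+$ writes $S(x)-T_+(x)$ as a non-negative Dirichlet form. So $\psi_+$ minimises every real defect, and on $C_q$ it is proportional to $\psi_{0,q}$. Its multicurve is locally constant, as in Proposition \ref{prop:constant}, and so is empty for every $C$.

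Thus the oper of the Schottky uniformisation is the unique one with a positive eigenfunction. It also follows that $S(x)\geq0$ for real $x$. Equivalently, the developing map of every real handlebody oper has non-positive Schwarzian derivative on the real intervals.

\subsection{Genus two}

Let $\Sigma$ be a pair of pants, so that $C$ has genus $2$ and three ovals. A multicurve consists of $n_1,n_2,n_3$ parallel copies of the three boundary curves. The spectrum on $L^2(SU(2)^2)^{SU(2)}$ is therefore indexed by $\ZZ_{\geq0}^3$. The corresponding oper is the grafting with weight $(2n_i+1)\pi$ along the $i$-th oval. As the three seams of $\Sigma$ are pinched, the eigenfunction tends to the spin network on the theta graph with labels $\frac12(n_2+n_3)$, $\frac12(n_3+n_1)$ and $\frac12(n_1+n_2)$.

\subsection{The adjoint group}

A character $\chi\in\Hom(\Gamma,\pm1)$ commutes with every $S(x)$, so it acts on $\psi_\mu$ by a sign which is locally constant in $C$. On the limiting spin network this sign is the value of $\chi$ on the class of $\mu$ in $H_1(\Sigma,\ZZ_2)$. Hence the spectrum for $PGL_2$, on $L^2(SO(3)^g)^{SO(3)}$, is simple and consists of the $T_\mu$ for which this class vanishes.

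\section{Conclusion and outlook}

We have used point defects on the real locus to turn the spectral problem for the quantum Hitchin system into an elliptic problem on $K^g$. This gave discreteness of the spectrum for every simple group. For $SL_2$ it gave a complete description of the spectrum, on every real curve of genus at least two with a real point.

The natural next step is higher rank. One expects the eigenvalues to be real opers which extend over the handlebody, and the limit of \S\ref{sec:degen} to be governed by three-point Gaudin models. What is missing for completeness is a replacement for the theorems of Thurston and of Scannell and Wolf, which we used both to label the opers and to keep them bounded under deformation.

A second question is whether reality is automatic, that is, whether every oper on a real curve which extends over the handlebody satisfies $T(\bar z)=\overline{T(z)}$. This would be an analogue in higher genus of the theorems of \cite{EG,MTV}.

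\appendix

\section{Estimates for the Poincar\'e series}\label{app}

\subsection{Convergence}\label{app:conv}

Cutting $\Sigma$ along $g$ disjoint geodesic arcs exhibits $\Gamma$ as a group pairing $2g$ disjoint closed discs orthogonal to $\RR\PP^1$. The reduced words of length $n$ give the nested discs of level $n$. By bounded distortion, each disc loses a fixed proportion of its real diameter on passing to the discs of the next level inside it. The spherical diameters of level $n$ therefore have sum $O(\vartheta^n)$ for some $\vartheta<1$.

For $z$ and $o$ in a compact subset of $\Omega$, the points $\gamma^{-1}z$ and $\gamma^{-1}o$ lie in a common disc of level $|\gamma|-n_0$, where $|\gamma|$ is the word length and $n_0$ is fixed. So the scalar coefficients in \eqref{eq:m} with $|\gamma|=n$ have absolute values summing to $O(\vartheta^n)$. In a small complex neighbourhood of $\M$ we have $\|\Ad_{\rho(\gamma)}\|\leq(1+\epsilon)^{|\gamma|}$, and the series converges there. All the constants can be taken uniform under small deformations of $\Gamma$.

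\subsection{Proof of Proposition \ref{prop:limit}}\label{app:degen}

Each edge of the universal cover of the graph has a neck coordinate on $\PP^1$, defined up to $\zeta\mapsto\pm1/\zeta$. Consider two edges at a common vertex, with vertex coordinates $t$ and $t'$. The function $1/t$ is holomorphic near $t'=0$. Hence the change of coordinate from $t'/\sqrt q$ to $\sqrt q/t$ maps the disc of radius $4$ into a disc of radius $O(\sqrt q)$ about $0$, with Lipschitz constant at most $\kappa q$ for a fixed $\kappa$. Composing such maps gives the following.
\begin{itemize}
\item[$(*)$] Seen in the coordinate of an edge $n\geq1$ steps away, the annulus $\frac14\leq|\zeta|\leq4$ of a given edge, together with everything beyond it, lies within spherical distance $O(\sqrt q)$ of $0$ or of $\infty$, according to the side. Its diameter is $O((\kappa q)^n)$.
\end{itemize}
There are $O(2^n)$ edges at distance $n$. The derivatives of $\Ad_{\rho(\gamma)}$ on $\M$ grow at most polynomially in $|\gamma|$. So the error terms below hold in every $C^m(\M)$.

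Fix a lift $\tilde e$ of $e$ and use its neck coordinate as $z$. The action of $S(x)$ on invariants does not depend on the framing point, so we may take $o=3$. Note that $\gamma^{-1}z$ is the coordinate of the point $z$ as seen from the edge $\gamma\tilde e$. By $(*)$, the terms $\gamma\neq1$ of \eqref{eq:m} sum to $O(q)$ on the annulus. Hence
\begin{equation}\label{eq:small}
r_0=-\frac{\mathrm{id}}{o-x}+O(q)\,,\qquad r_1=O(q)\,,\qquad v=O(q)\,.
\end{equation}

Next let $\delta$ be a generator of $\Gamma$, and consider $m_u(\delta o)$. Suppose that $\gamma\tilde e$ is at distance $n\geq1$ from the path joining $\tilde e$ to $\delta\tilde e$. Then $\gamma^{-1}o$ and $\gamma^{-1}\delta o$ are both near $0$ or both near $\infty$, at a distance $O(\sqrt q\,(\kappa q)^{n-1})$ from each other. These terms sum to $O(\sqrt q)$.

For the finitely many edges on the path, we use that $1/(w-x)$ tends to $-1/x$ as $w\to0$ and to $0$ as $w\to\infty$. The only values not covered by this are $\gamma^{-1}o=o$ for $\gamma=1$ and $\gamma^{-1}\delta o=o$ for $\gamma=\delta$. Let $b$ be the endpoint of $\tilde e$ on the side of $\infty$. Let $n_\gamma\in\{0,\pm1\}$ count the crossings of $\gamma\tilde e$ by the path from $b$ to $\delta b$, positively when it leaves $\gamma b$. We obtain
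\[
-m_u(\delta o)=\frac1x\sum_\gamma n_\gamma\Ad_{\rho(\gamma)}u+\frac1{o-x}\big(u-\Ad_{\rho(\delta)}u\big)+O(\sqrt q)\,.
\]
The sum is the variation of $\rho(\delta)$ obtained by inserting $u$ in the holonomy of $e$ at the end $b$. Call this vector field $Y_u$, and let $Z_u$ be infinitesimal conjugation. By \eqref{eq:E},
\[
E_u=x^{-1}Y_u+(o-x)^{-1}Z_u+O(\sqrt q)\,.
\]
Both $Y_u$ and $Z_u$ preserve Haar measure, so $\dv E_u=O(\sqrt q)$. Together with \eqref{eq:small} and \eqref{eq:formula}, this shows that
\[
S_q^e(x)-\tfrac12\sum_a\big(x^{-1}Y_{u_a}+(o-x)^{-1}Z_{u_a}\big)^2
\]
is a second-order operator with coefficients $O(\sqrt q)$. For invariant $\psi$ we have $Z_{u_a}\psi=0$. We also have $Z_{u_a}Y_{u_a}\psi=0$, since $[Z_u,Y_u]=0$. Finally $\frac12\sum_aY_{u_a}^2=C_e$, which proves the proposition. \qed

\end{document}
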